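\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\title{On the parallel approximability of the stable marriage problem with ties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gale--Shapley algorithm and its descendants compute stable matchings through long chains of proposals and rejections. No algorithm with polylogarithmic parallel time is known for this task, even for strict preferences. The fast algorithms that work for lists of any length leave an $\eps$ fraction of all acceptable pairs blocking, and these pairs may involve everybody. With ties on one side there is a further obstacle: the best known approximation factor for a largest stable matching, $1+1/\eu$, relies on solving a linear program, while linear-time proposal algorithms reach only $\frac{13}{9}$.

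We show that stable marriage has a deterministic approximation scheme in NC. In $\poly(\log n,1/\eps)$ time and near-linear work, our algorithm removes an $\eps$ fraction of the people and finds an exactly stable matching for all the others. A distributed version takes $\poly(\log\Delta,1/\eps)$ rounds, where $\Delta$ bounds the list length. In the presence of ties, the matching attains the best known sequential factors up to $\eps$: $1+1/\eu$ for one-sided ties and $\frac32$ in general. Run sequentially, the algorithm removes nobody and gives a $(1+1/\eu+\eps)$-approximation for one-sided ties in near-linear time. Removing only $n^{1-c}$ people, or leaving only $n^{2-c}$ blocking pairs, is impossible in NC unless $\mathrm{CC}\subseteq\mathrm{NC}$.
\end{abstract}

\section{Introduction}

An instance of the stable marriage problem is a bipartite graph $G=(A\cup B,E)$ on $n$ nodes, in which every node ranks its incident edges. The nodes in $A$ are called men and those in $B$ women. An edge outside a matching $M$ \emph{blocks} $M$ if each of its ends is either unmatched or strictly prefers this edge to its edge in $M$. A matching that no edge blocks is \emph{stable}. Gale and Shapley~\cite{GS62} proved that one always exists, using a proposal algorithm that runs in linear time. For strict rankings, all stable matchings match the same people~\cite{GS85}.

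Once rankings may contain \emph{ties}, stable matchings differ in size, and finding a largest one, $\opt$, is NP-hard~\cite{MIIMM02}. The factor $\frac32$ can be achieved~\cite{McD09}, also in linear time~\cite{Kir13,Pal14}, and it is optimal under the Small Set Expansion Hypothesis~\cite{DMM21}. More can be done for \emph{one-sided} ties, where the men's rankings are strict. Huang and Kavitha~\cite{HK15} designed a linear-time algorithm for this case, in which each man has two proposals. Bauckholt, Pashkovich and Sanit\`a~\cite{BPS18} showed that its approximation factor is exactly $\frac{13}{9}$. Lam and Plaxton~\cite{LP19} obtained $1+1/\eu\approx1.368$, which equals the integrality gap of the linear program used by Iwama et al.~\cite{IMY14}. Their algorithm needs an optimal solution of that program. This contrast between simple proposal rules and better factors is already pointed out in~\cite{BPS18}.

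All of these algorithms are sequential, since one rejection can start a chain of $\Omega(|E|)$ further rejections. Whether such chains can be avoided is an old question~\cite{GI89}. Stable marriage with strict preferences is complete for the class CC of problems reducible to comparator circuit evaluation~\cite{MS92,CFL14}, and CC is conjectured not to be contained in NC~\cite{CFL14}. Feder, Megiddo and Plotkin~\cite{FMP00} gave an algorithm with parallel time about $\sqrt{|E|}$. In distributed networks, polynomially many rounds are necessary~\cite{KP09}.

This has led to the study of almost stable matchings. Flor\'een et al.~\cite{FKPS10} showed that $O(\Delta^2/\eps)$ rounds of the Gale--Shapley algorithm leave at most $\eps|M|$ blocking edges, where $\Delta$ is the maximum degree. For long lists this is no gain. Ostrovsky and Rosenbaum~\cite{OR15} need only polylogarithmically many rounds for any $\Delta$, and Chang and Chatterjee~\cite{CC26} recently reached constantly many rounds with shared randomness. However, these two algorithms allow $\eps|E|$ blocking edges. Under such a guarantee every person may be in many blocking pairs, and the matching may be far smaller than a stable one.

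\paragraph{Our results and techniques.}
We show that all the instability can be confined to a few people, in polylogarithmic time and for lists of any length. Let $\rho=1$ for strict preferences, $\rho=1+1/\eu$ for one-sided ties, and $\rho=\frac32$ for arbitrary ties. Our main result, Theorem~\ref{thm:main}, computes a set $D$ of people and a matching $M$ such that
\[
M \text{ is stable in } G-D,\qquad |D|\le\eps|\opt|,\qquad |M|\ge(1/\rho-\eps)|\opt|.
\]
The algorithm is deterministic and takes $\poly(\log n,1/\eps)$ parallel time and near-linear work. With a few shared random bits it runs in $\poly(\log\Delta,1/\eps)$ distributed rounds, however large the network is. Truncating the Gale--Shapley algorithm gives such a set $D$ after $O(\Delta/\eps)$ rounds, so the dependence on $\Delta$ improves exponentially. To our knowledge, no NC algorithm with this guarantee was known even for strict preferences.

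There are three further consequences. For one-sided ties, an exactly stable matching within a factor $1+1/\eu+\eps$ of the optimum can be found in near-linear sequential time. In NC one can find an exactly stable assignment without removing any man, if the women's capacities may be changed by $\eps|\opt|$ in total (Corollary~\ref{cor:seats}). Finally, the size of the greedy matching for a given edge order, in any graph, can be approximated in NC within $1+\eps$ (Corollary~\ref{cor:greedy}). Theorem~\ref{thm:tight} shows that neither our bound on $|D|$ nor the bound of $\eps n^2$ blocking edges can be improved by a polynomial factor in NC, unless $\mathrm{CC}\subseteq\mathrm{NC}$.

The algorithm replaces the two proposals of~\cite{HK15} by fractional proposals along all edges at once. Their weights are updated multiplicatively, and they soon approximate a fractional stable matching. Teo and Sethuraman~\cite{TS98} round an \emph{exact} fractional stable matching by cutting all lists at a common quantile. This fails for an approximate one, because the two ends of an edge disagree as soon as the error exceeds the weight of the edge. Our main idea is to use the fractional solution only to \emph{shorten the lists}. The people on one side keep the edges that carry the top quarter of their proposals, and then we start afresh. We prove that this harms few people, and that for one of the two sides it discards about half of the edges. After $\log\Delta$ repetitions, a few rounds of the Gale--Shapley algorithm finish the job.

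Several ingredients come from earlier work. The identity in Lemma~\ref{lem:identities}(b) expresses the self-duality found by Roth, Rothblum and Vande Vate~\cite{RRV93}. The fractional step is an instance of the multiplicative weights method~\cite{AHK12}. In the parallel model, Young's algorithm for mixed packing and covering~\cite{You01} could serve the same purpose; our version is local. For one-sided ties we use the priorities of Lam and Plaxton~\cite{LP19}, and Section~\ref{sec:charging} is a version of their analysis that tolerates errors. For two-sided ties we use the edge duplication of Yokoi~\cite{Yok21} (see also~\cite{CKY25}).

\smallskip
\noindent{\bf Remark:} We do not improve the factor $1+1/\eu$, and we do not decide whether exact stable marriage is in NC. The exponents in our bounds are large, and we have not optimized them. Some dependence on $\Delta$ in the number of rounds is to be expected, because approximating a maximum matching within a constant factor takes $\Omega(\log\Delta/\log\log\Delta)$ rounds~\cite{KMW16}.

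\section{Algorithm for strict preferences}
\label{sec:algorithm}

We allow parallel edges, since they will arise from ties. We write $e\succ_v f$ if $v$ strictly prefers $e$ to $f$, and $e\succeq_v f$ if $v$ prefers $e$ or is indifferent. Let $\nu$ be the size of a maximum matching of $G$, and let $\Delta=2^k\ge2$ be an upper bound on the degrees. For $x\in\mathbb{R}^E_{\ge0}$, let $x(v)$ be the sum of $x_e$ over the edges at $v$, and let $|x|=\sum_e x_e$. For a matching $M$, let $V(M)$ be the set of matched people and $\chi^M$ its characteristic vector.

The algorithm has $k$ phases, each of which computes fractional proposals and then deletes edges. It has a parameter $\delta$, where $1/\delta\ge16$ is an integer.

\subsubsection*{How people propose.}
This procedure requires only the men's preferences to be strict. Every edge $e=(a,b)$ carries a \emph{proposal} $x_e$ and a \emph{complaint} $\lambda_e$. Define
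\[
s_e(x)=\sum_{f\succ_a e}x_f+\sum_{f\succeq_b e}x_f,
\qquad
r_e(\lambda)=\sum_{f\prec_a e}\lambda_f+\sum_{f\preceq_b e}\lambda_f .
\]
Thus $s_e(x)$ is the weight of the proposals that keep $e$ from blocking, and $r_e(\lambda)$ is the weight of the complaints that a proposal on $e$ answers. Let
\[
\eta=\delta^4/80,\qquad T=160(k+3)\delta^{-8},\qquad \pi(v)=\tfrac{3}{\delta}\max\{0,\,x(v)-1\}.
\]
Initially $x_e=\lambda_e=1/\Delta$ for all $e$. In each of $T$ iterations, all edges $e=(a,b)$ simultaneously perform
\begin{align*}
x_e&\leftarrow x_e(1+\eta g_e), &\text{where}\quad g_e&=\delta^3+r_e(\lambda)-\pi(a)-\pi(b),\\
\lambda_e&\leftarrow \lambda_e(1+\eta h_e), &\text{where}\quad h_e&=1-s_e(x)-\lambda(a)-\lambda(b).
\end{align*}
Each new value is rounded down to its leading $\lceil 2\log_2(1/\eta)\rceil+1$ binary digits, which loses at most a factor $1-\eta^2$. Let $\bar x$ and $\bar\lambda$ be the averages of the vectors held at the beginnings of the $T$ iterations. The procedure returns $\bar x$ and the set
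\[
Z=\{v:\bar\lambda(v)>\delta\}.
\]

\subsubsection*{How lists get shorter.}
Now let all preferences be strict, and let $G_0=G$. In phase $i=0,\dots,k-1$ we run the above procedure on $G_i$ and obtain $\bar x$ and $Z_i$. An edge $e$ of $G_i$ is \emph{early} for its end $v$ if
\[
\sum_{f\succ_v e}\bar x_f<\frac14 .
\]
The early edges form an initial segment of the list of $v$.

Next we choose a side, $A$ or $B$. The graph $G_{i+1}$ consists of the edges of $G_i$ that have no end in $Z_i$ and are early for their end on the chosen side. The \emph{deterministic} version chooses the side that leaves fewer edges. The \emph{randomized} version chooses by one fair coin, common to everybody.

A person on the chosen side is \emph{cut} if some edge of $G_i$ at this person is not early for him or her. The people who are cut and the people in $Z_i$ are \emph{marked in phase $i$}.

\subsubsection*{What is the output matching.}
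We run $R$ rounds of the Gale--Shapley algorithm on $G_k$. A man is \emph{active} if no woman holds him and he has an untried edge in $G_k$. In one round, every active man proposes along his best untried edge, and every woman keeps the best proposal she has received so far. The output $M$ consists of the proposals held at the end. Let $F$ be the set of men who are then still active. The set $D$ consists of $F$ and of all people who were marked in some phase and are unmatched in $M$.

\subsubsection*{Useful properties and notations.}
By K\H{o}nig's theorem $G$ has a vertex cover of size $\nu$. Hence $|E|\le\Delta\nu$, and $|x|\le\nu\max_v x(v)$ for every $x\ge0$. A stable matching is maximal, so $\nu\le2|\opt|$. The following two lemmas are standard, and we prove them in the Appendix.

\begin{lemma}\label{lem:identities}
Let the men's preferences be strict.
\begin{itemize}
\item[(a)] We have $\sum_e\lambda_es_e(x)=\sum_ex_er_e(\lambda)$ for all $x$ and $\lambda$. If $e$ does not block a matching $M$, then $s_e(\chi^M)\ge1$.
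\item[(b)] If the women's preferences are also strict, then $s_e(x)=x_e+\sum_{f\succ_ae}x_f+\sum_{f\succ_be}x_f$ for $e=(a,b)$, and every matching $M$ satisfies
\[
\sum_{e\in M}s_e(x)+\sum_{e\in E}x_e\,s_e(\chi^M)=\sum_{v\in V(M)}x(v).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:deletion}
Let all preferences be strict and let $W$ be a set of people. If $N$ is stable in $G$ and $M$ is stable in $G-W$, then $|V(M)\,\triangle\,V(N)|\le2|W|$ and $\bigl||M|-|N|\bigr|\le|W|$.
\end{lemma}

\section{Analysis}
\label{sec:analysis}

\subsection*{Proposals and complaints}
In this subsection the women may have ties. We first show that the weights stay bounded, no matter how large the degrees are.

\begin{lemma}\label{lem:bounded}
At all times, $\lambda(v)\le1$ and $x(v)\le1+\delta$ for every person $v$, and $|g_e|,|h_e|\le6$ for every edge $e$.
\end{lemma}

\begin{proof}
The first two bounds hold initially. Suppose they hold at the beginning of an iteration. Then $0\le r_e(\lambda)\le2$, $0\le\pi(v)\le3$ and $0\le s_e(x)\le2+2\delta$. This gives $|g_e|,|h_e|\le6$, so all weights remain positive.

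Every edge $e$ at $v$ has $h_e\le1-\lambda(v)$. So the new value of $\lambda(v)$ is at most $\lambda(v)+\eta\lambda(v)(1-\lambda(v))\le1$. Likewise, every edge $e$ at $v$ has $g_e\le3-\pi(v)\le\frac3\delta(1+\delta-x(v))$. Since $\frac{3\eta}{\delta}x(v)\le1$, the new value of $x(v)$ is at most $x(v)+(1+\delta-x(v))=1+\delta$.
\end{proof}

\begin{lemma}\label{lem:fractional}
The vector $\bar x$ and the set $Z$ satisfy the following statements.
\begin{itemize}
\item[(a)] $\bar x(v)\le1+\delta$ for every person $v$.
\item[(b)] $s_e(\bar x)\ge1-3\delta$ for every edge $e$ with no end in $Z$.
\item[(c)] $|Z|\le2\delta\nu$.
\item[(d)] $|\bar x|\ge|\opt|-\delta\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement (a) follows from Lemma~\ref{lem:bounded}. Let $\bar g_e$ and $\bar h_e$ be the averages of $g_e$ and $h_e$ over the iterations. We have $\ln(1+u)\ge u-u^2$ for $|u|\le\frac12$, and $\ln(1-\eta^2)\ge-2\eta^2$. Thus one iteration increases $\ln x_e$ by at least $\eta g_e-38\eta^2$. As $x_e$ starts at $1/\Delta$ and ends below $2$, we get
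\begin{equation}\label{eq:kappa}
\bar g_e\le\kappa:=38\eta+\frac{\ln(2\Delta)}{\eta T},\qquad\text{and in the same way}\qquad\bar h_e\le\kappa .
\end{equation}
Our parameters satisfy $\kappa+2/(\eta T)\le\delta^4$. Since $\bar h_e=1-s_e(\bar x)-\bar\lambda(a)-\bar\lambda(b)$ for $e=(a,b)$, statement (b) follows.

For (c) and (d), consider one iteration and let $\Gamma=\sum_e(x_eg_e+\lambda_eh_e)$. By Lemma~\ref{lem:identities}(a) the terms with $r_e$ and $s_e$ cancel, so
\[
\Gamma=\delta^3|x|+|\lambda|-\sum_vx(v)\pi(v)-\sum_v\lambda(v)^2 .
\]
The same lemma gives $\sum_{e\in\opt}r_e(\lambda)=\sum_e\lambda_es_e(\chi^{\opt})\ge|\lambda|$. Also $\pi(v)\le x(v)\pi(v)$, because $\pi(v)=0$ unless $x(v)>1$. Therefore
\[
\sum_{e\in\opt}g_e\ge\delta^3|\opt|+|\lambda|-\sum_vx(v)\pi(v).
\]
Combining the last two displays, we obtain
\begin{equation}\label{eq:one}
\delta^3|\opt|+\sum_v\lambda(v)^2\le\delta^3|x|+\sum_{e\in\opt}g_e-\Gamma .
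\end{equation}

The iteration increases $|x|+|\lambda|$ by at most $\eta\Gamma$. This quantity starts at $2|E|/\Delta\le2\nu$ and remains nonnegative. Hence the average of $\Gamma$ is at least $-2\nu/(\eta T)$. We average \eqref{eq:one} over the iterations, and use \eqref{eq:kappa} and the convexity of the square. This yields
\[
\delta^3|\opt|+\sum_v\bar\lambda(v)^2\le\delta^3|\bar x|+\delta^4\nu ,
\]
which implies (d). Since $|\bar x|\le(1+\delta)\nu$, it also implies $\delta^2|Z|\le\delta^3(1+2\delta)\nu$, and so (c) holds.
\end{proof}

\subsection*{Truncation}
For the rest of this section all preferences are strict. Let $E_i$ be the edge set of $G_i$. The symbol $\nu$ still refers to $G$. It bounds the size of every matching in $G_i$, so Lemma~\ref{lem:fractional}(a)--(c) holds in every phase.

\begin{lemma}\label{lem:halving}
In the deterministic version $|E_k|\le2\nu$. In the randomized version this holds in expectation.
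\end{lemma}

\begin{proof}
Suppose an edge $e$ of $G_i$ would survive under both choices of the side. Then $e$ has no end in $Z_i$ and is early for both its ends. By Lemma~\ref{lem:fractional}(b) we have $\bar x_e>1-3\delta-\frac12>\frac14$. Hence $e$ is the last early edge of each of its ends. Such edges form a matching, so there are at most $\nu$ of them.

The two candidates for $G_{i+1}$ thus have at most $|E_i|+\nu$ edges in total. So $|E_{i+1}|\le(|E_i|+\nu)/2$ holds for the smaller candidate, and in expectation for a random one. By induction the bound on $|E_k|$ is $\nu+|E_0|/2^k\le2\nu$.
\end{proof}

The next lemma is the heart of the analysis. A person who shortens his list risks ending up unmatched, and we show that this happens to few people.

\begin{lemma}\label{lem:truncation}
Let $N$ be a stable matching of $G_{i+1}$. Let $W$ be the set of people who are marked in phase $i$ and unmatched in $N$. Then $N$ is stable in $G_i-W$, and $|W|\le30\delta\nu$.
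\end{lemma}

\begin{proof}
By Lemma~\ref{lem:identities}(b), the function $s_e$ treats men and women alike. So we may assume that the chosen side is $A$. Let $U$ be the set of cut men who are unmatched in $N$. The people in $Z_i$ have no edges in $G_{i+1}$, so $W=U\cup Z_i$.

Let $e=(a,b)$ be an edge of $G_i$ that blocks $N$ and has no end in $Z_i$. Since $e$ is not in $G_{i+1}$, it is not early for $a$. If $a$ were matched in $N$, his edge would be early, and he would prefer it to $e$. Hence $a\in U$. This proves that $N$ is stable in $G_i-W$.

The early edges of a cut man have total weight at least $\frac14$. So the edges of $G_i$ that block $N$ have total weight at most
\[
\beta:=(1+\delta)|Z_i|+\sum_{a\in U}\Bigl(\bar x(a)-\frac14\Bigr).
\]
We now apply Lemma~\ref{lem:identities}(b) in $G_i$ to $\bar x$ and $N$. By Lemma~\ref{lem:fractional}(b) and Lemma~\ref{lem:identities}(a), the left-hand side of the identity is at least
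\[
(1-3\delta)|N|+|\bar x|-\beta .
\]
On the right-hand side, the matched women contribute at most $(1+\delta)|N|$, and the matched men at most $|\bar x|-\sum_{a\in U}\bar x(a)$. After cancelling, we are left with
\[
\frac{|U|}{4}\le4\delta|N|+(1+\delta)|Z_i|\le7\delta\nu .
\]
Thus $|W|\le28\delta\nu+2\delta\nu$.
\end{proof}

\begin{lemma}\label{lem:gs}
The output $M$ is stable in $G_k-F$, and $|F|\le|E_k|/R$.
\end{lemma}

\begin{proof}
A man outside $F$ has been rejected along every edge of $G_k$ that he prefers to his final status. The woman on such an edge holds a better proposal from then on. This gives the first claim.

In each round, every proposal causes at most one rejection, so the number of active men never increases. Hence each of the $R$ rounds has at least $|F|$ proposals. No edge is tried twice, and the second claim follows.
\end{proof}

It remains to show that the errors of the phases add up, rather than multiply. To this end we compare \emph{exact} stable matchings of consecutive graphs.

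\begin{theorem}\label{thm:strict}
Let all preferences be strict and let $0<\eps<1$. Choose $1/\delta=\lceil180k/\eps\rceil$ and $R=\lceil12/\eps\rceil$. Then $M$ is a stable matching of $G-D$. Moreover, $|D|\le\eps\nu$ in the deterministic version, and $\mathbb{E}|D|\le\eps\nu$ in the randomized version.
\end{theorem}

\begin{proof}
Everybody in $D$ is unmatched, so $M$ is a matching of $G-D$. Let $e$ be an edge of $G-D$. If $e\in E_k$, then $e$ does not block $M$ by Lemma~\ref{lem:gs}. Otherwise $e\in E_i\setminus E_{i+1}$ for some $i$. Since $Z_i\subseteq D$, the edge $e$ is not early for some person $v$ who is cut in phase $i$. As $v$ is marked and $v\notin D$, this person is matched in $M$, along an edge that was early in phase $i$. So $v$ prefers that edge to $e$, and $e$ does not block $M$.

To bound $|D|$, fix a stable matching of each $G_i$, and let $S_i$ be its set of matched people. Let $W_i$ be the set of people who are marked in phase $i$ and lie outside $S_{i+1}$. Lemmas~\ref{lem:deletion}, \ref{lem:truncation} and~\ref{lem:gs} give
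\[
|W_i|\le30\delta\nu,\qquad|S_i\setminus S_{i+1}|\le60\delta\nu,\qquad|S_k\setminus V(M)|\le2|F| .
\]
Consider a person who is marked in phase $i$ and unmatched in $M$. This person lies in $W_i$, or in $S_j\setminus S_{j+1}$ for some $i<j<k$, or in $S_k\setminus V(M)$. Hence
\[
|D|\le90k\delta\nu+3|F|\le\frac{\eps\nu}{2}+\frac{\eps|E_k|}{4},
\]
and Lemma~\ref{lem:halving} completes the proof.
\end{proof}

By Lemma~\ref{lem:deletion}, the output also tells correctly, for all but $2|D|$ people, whether they are matched in the stable matchings of $G$.

\subsection*{Running time}
We assume that $G$ has no isolated nodes. The algorithm performs $kT=O(\eps^{-8}\log^{10}\Delta)$ iterations, followed by $R$ rounds of proposals. An iteration decreases a weight by a factor of at most $2$. Because of the rounding, all numbers therefore have $O(T)$ bits.

An iteration consists of prefix sums along the preference lists and a constant number of arithmetic operations per edge. The deterministic version also counts edges once per phase. On a PRAM it thus takes $\poly(\log n,1/\eps)$ time and $|E|\,\poly(\log n,1/\eps)$ work, provided that $\Delta\le\poly(n,1/\eps)$.

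In the distributed model, each person is a processor who knows $\Delta$, $\eps$, and his or her own side and list. In every round, neighbors exchange messages of $O(\log n)$ bits. To perform an iteration, the two ends of each edge exchange their parts of $g_e$ and $h_e$. The randomized version needs no global information except its $k$ coins, so it takes $\poly(\log\Delta,1/\eps)$ rounds.

\section{Charging scheme}
\label{sec:charging}

We now turn to ties. We replace $G$ by an instance $G^*$ with strict preferences, in which every edge of $G$ has one or more parallel copies. The \emph{projection} of a matching of $G^*$ is the corresponding matching of $G$.

Suppose first that only the women have ties. Run the proposal procedure once on $G$ to obtain $\bar x$ and $Z$, and let $y=\bar x/(1+\delta)$. Let $E_Z$ be the set of edges with an end in $Z$. By Lemma~\ref{lem:fractional},
\begin{equation}\label{eq:y}
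y(v)\le1\ \text{ for all }v,\qquad s_e(y)\ge1-4\delta\ \text{ for }e\notin E_Z,\qquad|y|\ge|\opt|-2\delta\nu .
\end{equation}
For $e=(a,b)$ let $P_e=\sum_{f\succ_ae}y_f\in[0,1]$. The instance $G^*$ has a copy $(e,p)$ of $e$ for every \emph{priority} $p\in\{0,\delta,2\delta,\dots,1\}$ with $p\ge P_e$. Copies are ranked as follows.
\begin{itemize}
\item A man prefers lower priority. Among copies of equal priority he follows his ranking in $G$.
\item A woman follows her ranking in $G$. Within a tie she prefers higher priority, and she breaks the remaining ties in a fixed order.
\end{itemize}

\begin{lemma}\label{lem:projection}
For every set $D$, the projection of a stable matching of $G^*-D$ is stable in $G-D$.
\end{lemma}

\begin{proof}
Suppose that an edge $e=(a,b)$ of $G-D$ blocks the projection. Then $b$ prefers every copy of $e$ to her status. If $a$ is unmatched, the copy $(e,1)$ blocks in $G^*-D$. If $a$ is matched along $(f,p)$, then $e\succ_af$, so $P_e\le P_f\le p$. In this case the copy $(e,p)$ exists and blocks.
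\end{proof}

Fix a stable matching $N^*$ of $G^*$, with projection $N$. For a man $a$ who is matched along a copy of priority $p$, let $q_a=1+\delta-p\ge\delta$. For an unmatched man let $q_a=0$. Every edge $e=(a,b)$ with $y_e>0$ has $P_e<1$, and we define
\[
\alpha_e=\min\Bigl\{1,\ \frac{q_a}{1-P_e}\Bigr\}.
\]
The weight $y_e$ is distributed in two parts.
\begin{enumerate}
\item The man $a$ receives a charge of $\alpha_ey_e$.
\item The woman $b$ receives a charge of $(1-\alpha_e)y_e$.
\end{enumerate}
The total charge is $|y|$, and nobody receives more than $1$.

\begin{lemma}\label{lem:offered}
Let $e=(a,b)$ satisfy $y_e>0$ and $\alpha_e<1$. Then $b$ is matched in $N$ along some edge $f=(c,b)$. Moreover, if $e\succeq_bf$, then $q_a\ge q_c-\delta$.
\end{lemma}

\begin{proof}
We have $P_e<1-q_a\le1$, and $1-q_a$ is a multiple of $\delta$. So the copy $(e,1-q_a)$ exists. The man $a$ is either unmatched or matched with the higher priority $1-q_a+\delta$, so he prefers this copy to his status. Since it does not block $N^*$, the woman $b$ holds a copy $(f,1+\delta-q_c)$ that she ranks higher. If $e\succeq_bf$, this forces $1+\delta-q_c\ge1-q_a$.
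\end{proof}

\begin{lemma}\label{lem:men}
People who are unmatched in $N$ have charge zero. A matched man $a$ has charge at most $q_a+1/\eu$.
\end{lemma}

\begin{proof}
An unmatched man has $\alpha_e=0$ on all his edges of positive weight. An unmatched woman has $\alpha_e=1$ on all such edges, by Lemma~\ref{lem:offered}.

Let $a$ be matched. The claim is clear if $q_a>1$, so assume $q_a\le1$. The intervals $[P_e,P_e+y_e)$ of the edges at $a$ are disjoint subsets of $[0,1)$, and $\min\{1,q_a/(1-t)\}$ is nondecreasing in $t$. So the charge of $a$ is at most
\[
\int_0^1\min\Bigl\{1,\frac{q_a}{1-t}\Bigr\}\,dt=q_a+q_a\ln\frac1{q_a}\le q_a+\frac1\eu .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:women}
Let $f=(c,b)\in N\setminus E_Z$, and let $z_b$ be the total $y$-weight of the edges of $E_Z$ at $b$. Then $b$ has charge at most $1-q_c+5\delta+z_b$.
\end{lemma}

\begin{proof}
Let $\mu=\sum_{e\succeq_bf}y_e$. By \eqref{eq:y}, every edge $e\succeq_bf$ outside $E_Z$ satisfies
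\begin{equation}\label{eq:mu}
1-4\delta\le s_e(y)\le P_e+\mu .
\end{equation}
For $e=f$ we have $P_f\le1+\delta-q_c$, and so $\mu\ge q_c-5\delta$. Let
\[
\theta=\min\Bigl\{1,\ \frac{q_c-\delta}{\mu+4\delta}\Bigr\}\in[0,1].
\]
We claim that $\theta\mu\ge q_c-5\delta$. For $\theta=1$ this was just shown. Otherwise $\theta\mu=q_c-\delta-4\delta\theta\ge q_c-5\delta$.

Now let $e=(a,b)\succeq_bf$ be an edge outside $E_Z$ with $y_e>0$. If $\alpha_e<1$, then $q_a\ge q_c-\delta$ by Lemma~\ref{lem:offered}, and $1-P_e\le\mu+4\delta$ by \eqref{eq:mu}. So $\alpha_e\ge\theta$ in all cases. These edges have total weight at least $\mu-z_b$. Hence the charge of $b$ is at most $y(b)-\theta(\mu-z_b)\le1-q_c+5\delta+z_b$.
\end{proof}

\begin{lemma}\label{lem:onesided}
Every stable matching $N^*$ of $G^*$ satisfies $|\opt|\le(1+1/\eu)|N^*|+11\delta\nu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:men}, only matched people are charged. By Lemmas~\ref{lem:men} and~\ref{lem:women}, the two ends of an edge $(c,b)\in N\setminus E_Z$ together have charge at most $1+1/\eu+5\delta+z_b$. At most $|Z|$ edges of $N$ lie in $E_Z$, and the two ends of each have charge at most $2$. Finally, $\sum_bz_b\le|Z|$. Thus
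\[
|y|\le(1+1/\eu+5\delta)|N|+2|Z|\le(1+1/\eu)|N|+9\delta\nu ,
\]
and the lemma follows from \eqref{eq:y}.
\end{proof}

For ties on both sides we use the following known construction. Its proof is included in the Appendix.

\begin{lemma}[\cite{Yok21,CKY25}]\label{lem:twosided}
For arbitrary ties there is a strict instance $G^*$ with three copies of every edge, in which each person's ranking depends only on his or her side and ranking in $G$, such that the following holds. For every $D$, stable matchings of $G^*-D$ project to stable matchings of $G-D$. Every stable matching $N^*$ of $G^*$ satisfies $|\opt|\le\frac32|N^*|$.
\end{lemma}

\begin{theorem}\label{thm:main}
Let $G$ be a simple bipartite graph and $0<\eps<1$. Let $\rho=1$ for strict preferences, $\rho=1+1/\eu$ for one-sided ties, and $\rho=\frac32$ for arbitrary ties. A set $D$ of people and a stable matching $M$ of $G-D$ with
\[
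|D|\le\eps|\opt|\qquad\text{and}\qquad|M|\ge(1/\rho-\eps)|\opt|
\]
can be computed in each of the following ways.
\begin{itemize}
\item[(a)] Deterministically on a PRAM, in $\poly(\log n,1/\eps)$ time and $|E|\,\poly(\log n,1/\eps)$ work.
\item[(b)] In $\poly(\log\Delta,1/\eps)$ distributed rounds with $O(\log(\Delta/\eps))$ shared random bits. Here the two inequalities hold in expectation.
\item[(c)] Deterministically and with $D=\varnothing$, in $|E|\,\poly(\log n,1/\eps)$ sequential time.
\end{itemize}
\end{theorem}

\begin{proof}
For strict preferences let $G^*=G$. For one-sided ties construct $G^*$ as above, with $1/\delta=\lceil44/\eps\rceil$. For arbitrary ties use Lemma~\ref{lem:twosided}. In each case $G^*$ has $O(1/\eps)$ copies of every edge and the same value of $\nu$ as $G$. It can be built within the stated resources, and the copies of an edge can share one communication link.

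Let $N^*$ be a stable matching of $G^*$. By Lemmas~\ref{lem:deletion}, \ref{lem:onesided} and~\ref{lem:twosided}, and since $\nu\le2|\opt|$, we have
\[
|N^*|\ge\frac{|\opt|}{\rho}-\frac{\eps\nu}{4}\ge\Bigl(\frac1\rho-\frac\eps2\Bigr)|\opt| .
\]
For (c), compute $N^*$ by the Gale--Shapley algorithm and return its projection.

For (a) and (b), apply Theorem~\ref{thm:strict} to $G^*$ with $\eps/4$ in place of $\eps$. It gives a stable matching $M^*$ of $G^*-D$, where $|D|\le\eps\nu/4\le\eps|\opt|/2$. In case (b) this bound holds in expectation. The projection $M$ of $M^*$ is stable in $G-D$ by Lemmas~\ref{lem:projection} and~\ref{lem:twosided}. By Lemma~\ref{lem:deletion} we have $|M|\ge|N^*|-|D|$.
\end{proof}

Instead of removing people, we can adjust capacities, in the spirit of the near-feasible matchings of Nguyen and Vohra~\cite{NV18}. Suppose that each woman $b$ may be assigned up to $u_b$ men. An assignment is stable if there is no edge that its man strictly prefers to his status, and whose woman has a free place or strictly prefers it to one of her assigned edges.

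\begin{corollary}\label{cor:seats}
Within the bounds of Theorem~\ref{thm:main}(a), one can compute integer capacities $u_b\ge0$ with $\sum_{b\in B}|u_b-1|\le\eps|\opt|$, and an assignment of size at least $(1/\rho-\eps)|\opt|$ that is stable in $G$ for these capacities.
\end{corollary}

\begin{proof}
Take $M$ and $D$ from Theorem~\ref{thm:main}(a). Call an edge \emph{open} if its woman is outside $D$, and is either unmatched in $M$ or strictly prefers this edge to her edge in $M$. Add to $M$ a best open edge of each man in $D$ who has an open edge. Let $u_b=0$ for $b\in D$. For $b\notin D$, let $u_b$ be the number of men assigned to $b$, or $1$ if there are none. Each person in $D$ contributes at most $1$ to $\sum_b|u_b-1|$.

A woman matched in $M$ has no free place, and her edge in $M$ is her worst assigned edge. So only an open edge could block. A man in $D$ prefers no open edge to the one he chose. A man outside $D$ prefers no open edge to his status, because $M$ is stable in $G-D$.
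\end{proof}

\begin{corollary}\label{cor:greedy}
Given any graph with a linear order on its edges, the size of the greedy matching for this order can be approximated within $1+\eps$ in $\poly(\log n,1/\eps)$ parallel time and near-linear work.
\end{corollary}

\begin{proof}
Replace each node $v$ by a man $v'$ and a woman $v''$, and each edge $uv$ by $(u',v'')$ and $(v',u'')$. Let everybody prefer earlier edges. Every edge outside the greedy matching meets an earlier edge of that matching. So the two copies of the greedy edges form a stable matching. Now apply Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:deletion}.
\end{proof}

We finish by showing that the guarantee cannot be strengthened polynomially. It is CC-complete to decide whether a given node is matched in the lexicographically first maximal matching of a bipartite graph~\cite{MS92,CFL14}. That matching is stable if everybody ranks the opposite side by index. Hence it is CC-hard to decide whether a given person is matched in the stable matchings of a strict instance.

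\begin{theorem}\label{thm:tight}
Let $0<c<1$. Suppose that one of the following can be computed in NC for all strict instances with $n$ people:
\begin{itemize}
\item[(a)] a set $D$ with $|D|\le n^{1-c}$ and a stable matching of $G-D$;
\item[(b)] a matching with at most $n^{2-c}$ blocking edges.
\end{itemize}
Then $\mathrm{CC}\subseteq\mathrm{NC}$.
\end{theorem}

\begin{proof}
Let $H$ be a strict instance with $m$ people, and let $N$ be a stable matching of $H$. We show how to compute $V(N)$ in NC. Choose an integer $t$, polynomial in $m$, with $t^c>4m^4$.

For (a), let $G$ consist of $t$ disjoint copies of $H$. Since $(mt)^{1-c}<t$, some copy avoids $D$. The returned matching is stable on this copy, so it reveals $V(N)$ by Lemma~\ref{lem:deletion}.

For (b), let $G$ have $t$ clones of each person of $H$. For each edge $(a,b)$ of $H$, join all clones of $a$ to all clones of $b$. Each clone ranks its edges as in $H$, and ranks the edges to the clones of one person in a fixed order. Given the returned matching, let $x_e$ be the number of its edges lying over $e$, divided by $t$. Then $x(v)\le1$ for every person $v$ of $H$.

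For $e=(a,b)$ and $v\in\{a,b\}$, let $d_v=1-\sum_{f\succeq_ve}x_f$. Exactly $td_v$ clones of $v$ are unmatched or matched along an edge worse than $e$. Every such clone of $a$ forms a blocking edge with every such clone of $b$. Hence $t^2d_ad_b\le(mt)^{2-c}$, which gives $\min\{d_a,d_b\}<1/(2m)$. Thus $s_e(x)>1-1/(2m)$ for every edge $e$ of $H$.

Since $|N|\le m/2$, Lemma~\ref{lem:identities} yields $\sum_{v\in V(N)}x(v)\ge|N|+|x|-\frac14$. This can be rewritten as
\[
\sum_{a\in A\setminus V(N)}x(a)+\sum_{b\in B\cap V(N)}\bigl(1-x(b)\bigr)\le\frac14 ,
\]
where $A$ and $B$ are the sides of $H$. The same inequality holds with $A$ and $B$ exchanged. All terms are nonnegative, so $v\in V(N)$ if and only if $x(v)>\frac12$.
\end{proof}

In particular, unless $\mathrm{CC}\subseteq\mathrm{NC}$, the dependence on $1/\eps$ in Theorem~\ref{thm:main}(a) cannot be made polylogarithmic. Under the same assumption, the bound of $\eps|M|$ blocking edges from~\cite{FKPS10} cannot be achieved in NC for long lists.

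\section{Appendix}

\subsection*{Proofs from Sections~\ref{sec:algorithm} and~\ref{sec:charging}}

\begin{proof}[Proof of Lemma~\ref{lem:identities}]
(a) Both sides of the equation sum $\lambda_ex_f$ over the pairs with $f\succ_ae$ for a man $a$, and over the pairs with $f\succeq_be$ for a woman $b$. Suppose that $e=(a,b)$ does not block $M$. Then $e\in M$, or $M$ contains an edge $f\succ_ae$, or $M$ contains an edge $f\succeq_be$. In each case $s_e(\chi^M)\ge1$.

(b) The formula for $s_e$ is immediate. The right-hand side of the identity sums $x_f$ over all triples $(v,e,f)$ in which $e\in M$ and $f\in E$ are edges at $v$. A triple with $f\succ_ve$ is counted in the first sum on the left, and a triple with $e\succ_vf$ in the second. Each $e\in M$ has two triples with $f=e$, and each sum counts one of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deletion}]
Suppose that some component of $M\oplus N$ is a path $v_0,e_1,v_1,\dots,e_\ell,v_\ell$ with $\ell\ge1$ that avoids $W$. All its edges lie in $G-W$, so none of them blocks $M$ or $N$. The person $v_0$ is unmatched in the matching that does not contain $e_1$. Hence $e_2$ exists and $v_1$ prefers $e_2$ to $e_1$. By induction, $v_j$ prefers $e_{j+1}$ to $e_j$ for all $0<j<\ell$. But then $e_\ell$ blocks the matching in which $v_\ell$ is unmatched, a contradiction.

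So $M\oplus N$ has at most $|W|$ path components. Their end nodes form the set $V(M)\,\triangle\,V(N)$, and each path contributes at most $1$ to the difference between $|M|$ and $|N|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twosided}]
Let $e^1,e^2,e^3$ be the copies of an edge $e$. A man goes through his ties from best to worst. For each tie he lists the copies $e^1$ of its edges, and then the copies $e^2$. After all these he lists the copies $e^3$ of all his edges. A woman does the same with the superscripts $1$ and $3$ exchanged. The order within each group of copies is arbitrary.

If $e\succ_vf$, then $v$ ranks $e^2$ above every copy of $f$. So if $e$ blocks the projection of a matching, then $e^2$ blocks the matching itself. This proves the first statement.

Let $N$ be the projection of a stable matching $N^*$ of $G^*$. As $N$ is maximal, it suffices to show that $N\oplus\opt$ has no augmenting path with three edges. Suppose that $e=(a,b)\in\opt$, $f=(a',b)\in N$ and $g=(a',b')\in\opt$ form such a path, with $a$ and $b'$ unmatched in $N$. Let $f^i$ be the copy of $f$ in $N^*$.

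Neither $e^3$ nor $g^1$ blocks $N^*$. So $b$ ranks $f^i$ above $e^3$, and $a'$ ranks $f^i$ above $g^1$. The first fact excludes $i=1$ and the second excludes $i=3$. For $i=2$ they imply $f\succ_be$ and $f\succ_{a'}g$. Then $f$ blocks $\opt$, a contradiction.
\end{proof}

\end{document}
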